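\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\MM}{{\cal M}}
\newcommand{\HH}{{\cal H}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BE}{{\mathbb E}}
\newcommand{\fch}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Good measures and reduced measures for semilinear equations with general absorption}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $(-\Delta)^{\alpha/2}u+g(u)=\mu$, $0<\alpha\le2$, and its parabolic counterpart in a bounded open subset of $\BR^d$. Here $g$ is any continuous nondecreasing function vanishing on $(-\infty,0]$ and $\mu$ is a bounded measure. We prove that a solution exists if and only if $\mu^+$ passes an explicit integral test at $\mu^+$-almost every point, and we compute the reduced measure of every $\mu$. For $-\Delta u+e^u-1=\mu$, the test says that the upper average $(d-2)$-density of $\mu^+$ is at most $4\pi$. This answers the questions of Brezis, Marcus and Ponce on the form of the reduced measure for $g(u)=e^u-1$, $d\ge3$, and for $g(u)=e^{u^2}-1$, $d=2$.
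\end{abstract}

\section{Introduction}

Let $D\subset\BR^d$ be a smooth bounded domain and let $g:\BR\to\BR$ be a continuous nondecreasing function vanishing on $(-\infty,0]$ (all formulas for $g(u)$ below refer to $u\ge0$). The problem
\begin{equation}
\label{eq1.1}
-\Delta u+g(u)=\mu\quad\mbox{in }D,\qquad u=0\quad\mbox{on }\partial D,
\end{equation}
has a solution for every $\mu\in L^1(D)$ (see \cite{BS}). B\'enilan and Brezis \cite{BB} discovered that it may have none if $\mu$ is a bounded measure. Following Brezis, Marcus and Ponce \cite{BMP}, we call $\mu$ good if (\ref{eq1.1}) is solvable. It is proved in \cite{BMP} that among the good measures below a given $\mu$ there is a largest one. It is called the reduced measure and is denoted by $\mu^*$. If $g$ is replaced by $g\wedge n$ in (\ref{eq1.1}), then the solutions converge, as $n\to\infty$, to the solution with datum $\mu^*$.

The reduced measure is known explicitly in two classical cases. If $g(u)=u^q$, $q>1$, then by the theorem of Baras and Pierre \cite{BP1} one obtains $\mu^*$ by deleting the part of $\mu^+$ carried by a set of zero $W^{2,q/(q-1)}$-capacity. If $d=2$ and $g(u)=e^u-1$, then by the theorem of V\'azquez \cite{Va} one obtains $\mu^*$ by cutting the atoms of $\mu$ at the level $4\pi$. Two of the open problems listed in \cite{BMP} ask for an explicit formula for $\mu^*$ when
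\begin{equation}
\label{eq1.2}
g(u)=e^u-1,\quad d\ge3,\qquad\mbox{or}\qquad g(u)=e^{u^2}-1,\quad d=2.
\end{equation}

In the first of these cases, Bartolucci, Leoni, Orsina and Ponce \cite{BLOP} proved that $\mu$ is good if $\mu\le4\pi\HH^{d-2}$, where $\HH^{d-2}$ is the Hausdorff measure. Ponce \cite{P1} showed that this condition is not necessary; see also the monograph \cite{P2}. Other conditions for exponential nonlinearities, stated in terms of Orlicz capacities or fractional maximal functions, are given in \cite{Ve,BNV}, but they do not characterize good measures. For general $g$, it is known that $\mu$ is good exactly when $\mu=f-\Delta v$ with $f$ and $g(v)$ integrable (see \cite{BMP}, and \cite{K} for nonlocal operators). This leaves open how to decide whether such a $v$ exists. To our knowledge, neither question in (\ref{eq1.2}) has been answered.

In this paper we compute $\mu^*$ for every $g$ and every $\mu$. No convexity or growth condition is imposed on $g$. Let
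\[
V(x,r)=\frac1{|S^{d-1}|}\int_r^1\frac{\mu^+(B(x,\rho))}{\rho^{d-1}}\,d\rho,\qquad
\gamma(v)=\int_1^{v\vee1}\frac{g(k)}{k^2}\,dk .
\]
For (\ref{eq1.1}), our main result (Theorem \ref{th5.3}) says that
\begin{equation}
\label{eq1.3}
\mu^*=\theta\cdot\mu^+-\mu^-,\qquad
\theta(x)=\sup\Big\{a\in[0,1]:\int_0^1\gamma\big(aV(x,r)\big)\,r\,dr<\infty\Big\}.
\end{equation}
In particular, $\mu$ is good if and only if $\theta=1$ $\mu^+$-a.e. In the cases (\ref{eq1.2}) this gives the following answers.
\begin{enumerate}[{-}]
\item If $g(u)=e^u-1$ and $d\ge2$, then $\theta=\min\{1,4\pi/\Theta\}$, where
\begin{equation}
\label{eq1.4}
\Theta(x)=\limsup_{r\downarrow0}\frac1{\log(1/r)}\int_r^1\frac{\mu^+(B(x,\rho))}{\omega_{d-2}\,\rho^{d-2}}\,\frac{d\rho}{\rho}
\end{equation}
and $\omega_n$ is the volume of the unit ball in $\BR^n$, $\omega_0=1$. The function $\Theta$ is the upper average (or order-two) density of Bedford and Fisher \cite{BF}.
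\item If $g(u)=e^{u^2}-1$ and $d=2$, then $\theta=\min\{1,2\sqrt2\,\pi/\Theta'\}$, where
\begin{equation}
\label{eq1.5}
\Theta'(x)=\limsup_{r\downarrow0}\frac1{\sqrt{\log(1/r)}}\int_r^1\mu^+(B(x,\rho))\,\frac{d\rho}{\rho}.
\end{equation}
\end{enumerate}

We prove the theorem in an arbitrary bounded open set $D$, for every $\alpha\in(0,2]$, and for both of the equations
\begin{align}
\label{eq1.6}
(-\Delta)^{\alpha/2}u+g(u)&=\mu\quad\mbox{in }D,\\
\label{eq1.7}
\partial_tu+(-\Delta)^{\alpha/2}u+g(u)&=\mu\quad\mbox{in }[0,T)\times D,
\end{align}
with $u=0$ outside $D$. In (\ref{eq1.7}), $\mu$ is a measure in space-time whose part on $\{0\}\times D$ is the initial datum. For earlier results on these equations, with power or subcritical $g$, see \cite{BrF,BP2,CV,K}.

The use of the semigroup in the proof is suggested by the paper of Klimsiak and Rozkosz \cite{KR} on smooth measures for nonlocal parabolic operators. To decompose such a measure, they cut it along a nest and regularize each piece by the resolvent, with parameters tuned to that piece so that the errors are summable. (In the elliptic setting this device goes back to \cite{BGO}.) For the converse, they pass to additive functionals of the space-time process. Both halves of this scheme have analogues below for measures which charge polar sets, although no theorem of \cite{KR} applies to them.

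In Section \ref{sec3} we regularize the mass sitting at a point $z$ over a time comparable with $S_k\mu(z)$, the last time at which the mean of the potential along the process started at $z$ exceeds a level $k$. This splits the potential into a part bounded by $(1+\eps)k$ and a part whose $L^1$ norm is at most $C_\eps\int S_k\mu\,d\mu$. This estimate is the main new step. It may be viewed as a version of Wolff's inequality \cite{HW} for a single level. It matters that the factor $1+\eps$ is arbitrarily close to one, because any fixed loss would change the constant $4\pi$.

In Section \ref{sec4} we prove necessity. If a solution exists, then a certain additive functional has finite expectation, and we bound this expectation from below by the test integral. Functionals of this kind are familiar from Dynkin's theory of traces \cite{Dy}. Lemmas \ref{lem3.1} and \ref{lem4.1} are elementary forms of the domination principle and the Fatou--Na\"im--Doob theorem (see \cite{Do}). The main theorem is proved in Section \ref{sec5}, and exponential nonlinearities are treated in Section \ref{sec6}.

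\section{Preliminaries}
\label{sec2}

Throughout, $d\ge1$, $0<\alpha\le2$, $D\subset\BR^d$ is a bounded open set, and $g$ is as in the introduction. The letter $m$ stands for Lebesgue measure on $\BR^d$ or on $\BR^{1+d}$, and balls are open. We write $\MM_b(E)$ for the space of bounded signed Borel measures on $E$, with the total variation norm $\|\cdot\|$, and $\MM^+_b(E)$ for its positive cone.

\subsection{Stable processes and space-time potentials}

Let $X$ be the L\'evy process in $\BR^d$ with $X_0=0$ and $\BE e^{i\xi\cdot X_s}=e^{-s|\xi|^\alpha}$. Let $p_s$ be the density of $X_s$ and $P_s$ the convolution with $p_s$. Since $p_s$ is radial, we also write $p_s(\rho)$ for its value at points of norm $\rho$. We have $p_s(\rho)=s^{-d/\alpha}p_1(s^{-1/\alpha}\rho)$, and $p_1$ is continuous, strictly positive and decreasing. If $\alpha=2$, then $p_s(\rho)=(4\pi s)^{-d/2}e^{-\rho^2/4s}$. If $\alpha<2$, then by \cite[Theorem 2.1]{BG},
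\begin{equation}
\label{eq2.1}
\lim_{\rho\to\infty}\rho^{d+\alpha}p_1(\rho)\in(0,\infty).
\end{equation}
In both cases,
\begin{equation}
\label{eq2.2}
p_s(y)\le C(s^{1/\alpha}+|y|)^{-d}.
\end{equation}

The potential of $\mu\in\MM_b^+(\BR^{1+d})$ is the function
\[
R\mu(t,y)=\int_{\{\tau<t\}}p_{t-\tau}(y-x)\,\mu(d\tau\,dx).
\]
By (\ref{eq2.2}), it is bounded on every set at positive distance from the support of $\mu$. For $t\in\BR$ and $h>0$,
\begin{equation}
\label{eq2.3}
P_h\big(R\mu(t,\cdot)\big)\le R\mu(t+h,\cdot),\qquad \int_{\BR^d}R\mu(t,y)\,dy\le\|\mu\|.
\end{equation}
For $z=(\tau,x)$, let $Z^z_s=(\tau+s,x+X_s)$. Fubini's theorem gives the duality formula
\begin{equation}
\label{eq2.4}
\int fR\mu\,dm=\int\Big(\BE\int_0^\infty f(Z^z_s)\,ds\Big)\,\mu(dz)
\end{equation}
for Borel $f\ge0$.

\subsection{Good measures}

Let $\zeta_x$ be the exit time of $x+X$ from $D$. Since $D$ is bounded, $\sup_x\BE\zeta_x<\infty$. The transition density of the killed process is given by Hunt's formula
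\[
p^D_s(x,y)=p_s(y-x)-\BE\big[p_{s-\zeta_x}(y-x-X_{\zeta_x});\,\zeta_x<s\big],\quad x,y\in D.
\]
Therefore, by (\ref{eq2.2}),
\begin{equation}
\label{eq2.5}
0\le p_s(y-x)-p_s^D(x,y)\le C\dist(y,D^c)^{-d}.
\end{equation}
We treat (\ref{eq1.6}) and (\ref{eq1.7}) together. In the \emph{elliptic case} we put
\[
E=D,\qquad G\mu(y)=\int_D\int_0^\infty p^D_s(x,y)\,ds\,\mu(dx),
\]
and in the \emph{parabolic case}, for a fixed $T\in(0,\infty)$,
\[
E=[0,T)\times D,\qquad G\mu(t,y)=\int_{[0,t)\times D}p^D_{t-\tau}(x,y)\,\mu(d\tau\,dx).
\]
In both cases $G$ is a bounded operator from $\MM_b(E)$ to $L^1(E)$. A function $f\in L^1(E)$ is identified with the measure $f\cdot m$.

\begin{definition}
A function $u\in L^1(E)$ is a solution with datum $\mu\in\MM_b(E)$ if $g(u)\in L^1(E)$ and
\[
u+G(g(u))=G\mu\quad m\mbox{-a.e.}
\]
If such a function exists, $\mu$ is called good.
\end{definition}

For (\ref{eq1.1}) in a smooth domain this is equivalent to the definition in \cite{BMP}. The next lemma is standard (cf.\ \cite{BMP,K}). We include a proof that covers both cases.

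\begin{lemma}
\label{lem2.1}
\begin{enumerate}[\rm(i)]
\item If $u_1,u_2$ are solutions with data $\mu_1,\mu_2$, then
\[
\|g(u_1)-g(u_2)\|_{L^1}\le\|\mu_1-\mu_2\|.
\]
\item The set of good measures is closed in $\MM_b(E)$.
\item If $g(G\mu^+)\in L^1(E)$, then $\mu$ is good.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Define $G_n$ as $G$, with $e^{-ns}p^D_s$ in place of $p^D_s$. Then $nG_n$ is a positive contraction from $\MM_b(E)$ to $L^1(E)$, $G=G_n+nG_nG$, and $nG_nh\to h$ in $L^1(E)$ for $h\in L^1(E)$. Let $w=u_1-u_2$ and $h=g(u_1)-g(u_2)$. Since $w=G(\mu_1-\mu_2-h)$,
\[
\int_{\{w>0\}}G_n(\mu_1-\mu_2-h)\,dm=\int_{\{w>0\}}(w-nG_nw)\,dm\ge\int_E(w^+-nG_nw^+)\,dm\ge0.
\]
Thus $\int_{\{w>0\}}nG_nh\,dm\le\|(\mu_1-\mu_2)^+\|$. As $g$ is nondecreasing, the left-hand side tends to $\|h^+\|_{L^1}$. Exchanging the indices and adding gives (i).

(ii) Let $u_n$ be solutions with data $\mu_n\to\mu$. By (i), $g(u_n)$ converges in $L^1(E)$ to some $h$. Then $u_n\to u:=G\mu-Gh$ in $L^1(E)$, and $h=g(u)$ by the continuity of $g$.

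(iii) Let $f_0=g(G\mu^+)$ and ${\cal C}=\{f\in L^1(E):0\le f\le f_0\}$. The map $\Psi(f)=g(G\mu-Gf)$ sends ${\cal C}$ into itself and is continuous by dominated convergence. Every sequence in ${\cal C}$ has a subsequence of the form $\phi_nf_0$, where $0\le\phi_n\le1$ and $\phi_n\to\phi$ weakly$^*$ in $L^\infty(E)$. Then $G(\phi_nf_0)\to G(\phi f_0)$ at every point where $Gf_0$ is finite, so $\Psi(\phi_nf_0)$ converges in $L^1(E)$. Hence $\Psi({\cal C})$ is relatively compact. By Schauder's theorem, $\Psi$ has a fixed point $f$, and $u=G\mu-Gf$ is a solution.
\end{proof}

\subsection{The integral test}

For $\mu\in\MM^+_b(\BR^{1+d})$, $z=(\tau,x)$ and $s>0$, let
\begin{equation}
\label{eq2.6}
U_s\mu(z)=\BE R\mu(Z^z_s)=\int_{\{\tau'<\tau+s\}}p_{2s+\tau-\tau'}(x-x')\,\mu(d\tau'\,dx').
\end{equation}
For $\mu\in\MM_b^+(\BR^d)$, $x\in\BR^d$ and $0<s<1$, let
\begin{equation}
\label{eq2.7}
U_s\mu(x)=\kappa\int_{s^{1/\alpha}}^1\frac{\mu(B(x,\rho))}{\rho^{d-\alpha}}\,\frac{d\rho}\rho,\qquad
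\kappa=\frac{2^{1-\alpha}\,\Gamma((d+2-\alpha)/2)}{\pi^{d/2}\,\Gamma(\alpha/2)},
\end{equation}
and let $U_s\mu(x)=0$ for $s\ge1$. If $\alpha=2$, then $\kappa=1/|S^{d-1}|$. In either setting, for $k>0$ and $a\ge0$ we define
\begin{equation}
\label{eq2.8}
S_k\mu(z)=\sup\{s>0:U_s\mu(z)>k\},\qquad W_a\mu(z)=\int_1^\infty g(ak)\,S_k\mu(z)\,\frac{dk}{k^2},
\end{equation}
with $\sup\emptyset=0$, and
\begin{equation}
\label{eq2.9}
\theta_\mu(z)=\sup\{a\in[0,1]:W_a\mu(z)<\infty\}.
\end{equation}

Each $U_s\mu$ is lower semicontinuous. Hence so is $(k,z)\mapsto S_k\mu(z)$, and $W_a\mu$, $\theta_\mu$ are Borel functions. The quantity $S_k\mu$ decreases with $k$, and $W_a\mu$ increases with $a$ and with $\mu$. In (\ref{eq2.6}) we have $U_s\mu\le p_s(0)\|\mu\|$, and (\ref{eq2.7}) is bounded when $s$ stays away from zero. So in both settings $\sup_zS_k\mu(z)$ is finite and tends to zero as $k\to\infty$.

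\begin{remark}
\label{rem2.2}
The function (\ref{eq2.7}) is nonincreasing in $s$, so $S_k\mu(x)=\int_0^1\fch_{\{U_s\mu(x)>k\}}\,ds$. By Fubini's theorem, $W_a\mu(x)$ is finite if and only if $\int_0^1\gamma(aU_s\mu(x))\,ds$ is finite. For $\alpha=2$, the substitution $s=r^2$ shows that $\theta_{\mu^+}$ is the function $\theta$ of (\ref{eq1.3}).
\end{remark}

\section{Decomposition of potentials}
\label{sec3}

In this section and the next, all measures belong to $\MM^+_b(\BR^{1+d})$. One can think of $R\mu$ as the density of particles emitted by $\mu$. Our first lemma says that the particles which have visited the set $\{R\mu\le w\}$ have density at most $w$.

\begin{lemma}
\label{lem3.1}
Let $w=c+R\lambda$ with $c\ge0$, and let $F\subset\BR$ be countable. For $z=(\tau,x)$ and $t\in\BR$, define the event
\[
H(z,t)=\big\{R\mu(Z^z_{r-\tau})\le w(Z^z_{r-\tau})\mbox{ for some }r\in F\mbox{ with }\tau<r<t\big\}.
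\]
Then for every $t\in\BR$ and every Borel set $B\subset\BR^d$,
\begin{equation}
\label{eq3.1}
\int_{\{\tau<t\}}\BP\big(H(z,t),\,x+X_{t-\tau}\in B\big)\,\mu(dz)\le\int_Bw(t,y)\,dy.
\end{equation}
\end{lemma}
\begin{proof}
By monotone convergence, we may assume that $F$ consists of finitely many points $r_1<\dots<r_n<t$. Put $r_{n+1}=t$, and let $\nu_i(B)$ be the left-hand side of (\ref{eq3.1}) with $r_i$ in place of $t$. Then $\nu_1=0$. Let $C_i=\{y:R\mu(r_i,y)\le w(r_i,y)\}$. The event $H(z,r_{i+1})$ is empty if $\tau\ge r_i$, and otherwise equals $H(z,r_i)\cup\{x+X_{r_i-\tau}\in C_i\}$. So, by the Markov property,
\[
\nu_{i+1}=P_{r_{i+1}-r_i}\big(\fch_{C_i^c}\cdot\nu_i+\fch_{C_i}R\mu(r_i,\cdot)\cdot m\big).
\]
If $\nu_i\le w(r_i,\cdot)\cdot m$, then the measure in parentheses satisfies the same bound, and (\ref{eq2.3}) gives $\nu_{i+1}\le w(r_{i+1},\cdot)\cdot m$. The lemma follows by induction.
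\end{proof}

\begin{proposition}
\label{prop3.2}
For every $\eps>0$ there is $C=C(d,\alpha,\eps)$ such that for all $\mu$ and all $k>0$,
\begin{equation}
\label{eq3.2}
\int_{\BR^{1+d}}\big(R\mu-(1+\eps)k\big)^+\,dm\le C\int S_k\mu\,d\mu.
\end{equation}
\end{proposition}
\begin{proof}
It is enough to prove (\ref{eq3.2}) for $\eps<1/4$, with $(1+\eps)^2/(1-2\eps)$ in place of $1+\eps$. Fix $\delta>0$ and put $\ell(z)=S_k\mu(z)+\delta$. Let $H(z,t)$ be the events of Lemma \ref{lem3.1} for $w=(1+\eps)k$ and $F=\BQ$.

{\em Step 1.} We find $N=N(d,\alpha,\eps)$ such that
\begin{equation}
\label{eq3.3}
\BP\big(H(z,\tau+N\ell(z))\big)\ge1-\eps\quad\mbox{for all }z=(\tau,x).
\end{equation}
By Scheff\'e's lemma and bounded convergence,
\[
\chi(h):=\BE\int_{\BR^d}|p_{1-h}(y-X_h)-p_1(y)|\,dy\to0\quad\mbox{as }h\downarrow0.
\]
Choose $n$ with $(1+\eps)^{-n}\le\eps/2$, and then $L>4$ such that $\chi(h)\le\eps/(2n)$ for $h\le2/L$. Given $z$, for $j=1,\dots,n$ pick $s_j\in(L^j\ell(z),2L^j\ell(z))$ with $\tau+s_j\in\BQ$, and let
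\[
A_j=\{R\mu(Z^z_{s_j})>(1+\eps)k\}.
\]
Since $s_j>S_k\mu(z)$, we have $\BE R\mu(Z^z_{s_j})\le k$, so $\BP(A_j)\le(1+\eps)^{-1}$. By the Markov property and scaling,
\[
\BE\big|\BP(A_j\,|\,X_s,\,s\le s_{j-1})-\BP(A_j)\big|\le\chi(s_{j-1}/s_j)\le\frac{\eps}{2n},\quad j\ge2.
\]
Therefore
\[
\BP(A_1\cap\dots\cap A_j)\le\frac{\BP(A_1\cap\dots\cap A_{j-1})}{1+\eps}+\frac\eps{2n},
\]
and by iteration $\BP(A_1\cap\dots\cap A_n)\le\eps$. This is (\ref{eq3.3}) with $N=2L^n$.

{\em Step 2.} We regularize the kernel at each point $z$ on the time scale $b(z)=N\ell(z)$. Choose $A$ with $\BP(|X_1|>A)\le\eps$. For $b>0$, let
\[
q_b(s,y)=p_{s-b}(|y|+Ab^{1/\alpha})\quad\mbox{if }s>b,\qquad q_b(s,y)=0\quad\mbox{if }s\le b.
\]
Take $b=b(z)$. The event $H(z,\tau+b)\cap\{|X_b|\le Ab^{1/\alpha}\}$ depends only on $(X_s)_{s\le b}$ and has probability at least $1-2\eps$. By the Markov property at time $b$ and the radial monotonicity of $p_s$, for $t>\tau$ we get
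\[
\BP\big(H(z,t),\,x+X_{t-\tau}\in B\big)\ge(1-2\eps)\int_Bq_{b(z)}(t-\tau,y-x)\,dy.
\]
Hence, by Lemma \ref{lem3.1},
\begin{equation}
\label{eq3.4}
\int q_{b(z)}(t-\tau,y-x)\,\mu(dz)\le\frac{1+\eps}{1-2\eps}\,k\quad\mbox{for $m$-a.e. }(t,y).
\end{equation}

{\em Step 3.} We estimate the error. Let $e_b(s,y)=(p_s(y)-(1+\eps)q_b(s,y))^+$ for $s>0$, and $e_b(s,y)=0$ for $s\le0$. By scaling, $\int e_b\,dm=bJ$, where $J=\int e_1\,dm$. We claim that $J<\infty$. Since $\int e_1(s,y)\,dy\le1$, only large $s$ need to be considered.

Let $\alpha<2$. With $\beta=(s/(s-1))^{1/\alpha}$ and $\rho=s^{-1/\alpha}|y|$, we have
\[
\frac{q_1(s,y)}{p_s(y)}=\beta^d\,\frac{p_1(\beta\rho+A(s-1)^{-1/\alpha})}{p_1(\rho)}.
\]
By (\ref{eq2.1}) and the continuity and positivity of $p_1$, this tends to one as $s\to\infty$, uniformly in $\rho\ge0$. So $e_1(s,\cdot)=0$ for large $s$.

Let $\alpha=2$. If $s\ge2$ and $|y|\le cs$, then
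\[
\log\frac{p_s(y)}{q_1(s,y)}\le\frac{(|y|+A)^2}{4(s-1)}-\frac{|y|^2}{4s}\le\frac{c^2}2+Ac+\frac{A^2}{4(s-1)}.
\]
For a small fixed $c>0$ and all large $s$, this is less than $\log(1+\eps)$. Then $\int e_1(s,y)\,dy\le\BP(|X_s|>cs)$, which decays exponentially in $s$. This proves the claim.

By (\ref{eq3.4}) and the inequality $p_s\le(1+\eps)q_b(s,\cdot)+e_b(s,\cdot)$,
\[
R\mu(t,y)\le\frac{(1+\eps)^2}{1-2\eps}\,k+\int e_{b(z)}(t-\tau,y-x)\,\mu(dz)\quad m\mbox{-a.e.}
\]
The last term has integral $JN\int(S_k\mu+\delta)\,d\mu$. It remains to let $\delta\downarrow0$.
\end{proof}

\begin{corollary}
\label{cor3.3}
Let $0<b<a$ and $c\ge0$. If $\int W_a\mu\,d\mu<\infty$, then $g(bR\mu+c)$ is integrable on bounded subsets of $\BR^{1+d}$.
\end{corollary}
\begin{proof}
Choose $\eps>0$ with $b(1+3\eps)<a$. By (\ref{eq3.2}),
\[
m\big(R\mu>(1+2\eps)k\big)\le\frac C{\eps k}\int S_k\mu\,d\mu.
\]
We multiply this by $g(ak)/k$ and integrate over $k\ge1$. The result is
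\[
\int\Big(\int_1^\infty\fch_{\{(1+2\eps)k<R\mu\}}\,g(ak)\,\frac{dk}k\Big)\,dm\le\frac C\eps\int W_a\mu\,d\mu<\infty.
\]
Where $R\mu$ exceeds a sufficiently large constant, the inner integral is at least
\[
g\Big(\frac{aR\mu}{1+3\eps}\Big)\log\frac{1+3\eps}{1+2\eps}\ge g(bR\mu+c)\log\frac{1+3\eps}{1+2\eps}.
\]
Elsewhere $g(bR\mu+c)$ is bounded.
\end{proof}

\section{Additive functionals and necessity of the test}
\label{sec4}

A solution differs from the potential of $\mu^+$ by the potential of $\mu^-+g(u)\cdot m$. We first show that corrections of this type are negligible just after a typical point of the measure.

\begin{lemma}
\label{lem4.1}
Let $K\subset\BR^{1+d}$ be compact, let $\lambda|_K\ll m$, and let $\eps,\eta>0$. Then for $\mu$-a.e.\ $z\in K$ there are $M<\infty$ and $s_0>0$ such that
\begin{equation}
\label{eq4.1}
\BP\big(R\lambda(Z^z_s)>\eps R\mu(Z^z_s)+M\big)\le\eta\quad\mbox{for a.e. }s\in(0,s_0).
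\end{equation}
\end{lemma}
\begin{proof}
Let $h$ be the density of $\lambda|_K$. The measures
\[
\lambda_n=(h\wedge n)\fch_K\cdot m+\fch_{\{\dist(\cdot,K)\ge1/n\}}\cdot\lambda
\]
increase to $\lambda$. Given $\delta>0$, fix $n$ such that $\lambda'=\lambda-\lambda_n$ has mass at most $\delta$. There are an open set $O\supset K$ and a constant $M$ such that $R\lambda_n\le M$ on $O$. Let $Q=\{\eps R\mu\le R\lambda'\}$.

We apply Lemma \ref{lem3.1} with $w=R(\lambda'/\eps)$, $F=\xi+\BQ$ and $B=\BR^d$, and let $t\to\infty$. By (\ref{eq2.3}), for every $\xi\in\BR$,
\begin{equation}
\label{eq4.2}
\int\BP\big(Z^z_s\in Q\mbox{ for some $s>0$ with }\tau+s\in\xi+\BQ\big)\,\mu(dz)\le\delta/\eps.
\end{equation}
Let $\pi(z)$ be the probability that $\{s>0:Z^z_s\in Q\}$ has positive Lebesgue measure. A subset of $\BR$ of positive measure meets $\xi+\BQ$ for a.e.\ $\xi$. So, integrating (\ref{eq4.2}) over $\xi\in(0,1)$, we obtain $\int\pi\,d\mu\le\delta/\eps$. Moreover, by Fubini's theorem, $\BP(Z^z_s\in Q)\le\pi(z)$ for a.e.\ $s>0$.

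The event in (\ref{eq4.1}) is contained in $\{Z^z_s\in Q\}\cup\{Z^z_s\notin O\}$, and $\BP(Z^z_s\notin O)\to0$ as $s\downarrow0$ if $z\in K$. Hence the assertion holds at every $z\in K$ with $\pi(z)\le\eta/2$. The remaining points have $\mu$-measure at most $2\delta/(\eps\eta)$, and $\delta$ is arbitrary.
\end{proof}

The time $S_k\mu(z)$ is defined through the mean of the potential. The next lemma shows that around this time the potential itself is at least $(1-\eps)k$ with probability bounded from below.

\begin{lemma}
\label{lem4.2}
For every $\eps\in(0,1)$ there is $\eta=\eta(d,\alpha,\eps)\in(0,1)$ with the following property. If $S:=S_k\mu(z)>0$, then there is an interval $I\subset(0,2S]$ of length at least $\eta S$ such that
\[
\BP\big((1-\eps)k\le R\mu(Z^z_s)\le k/\eta\big)\ge2\eta,\quad s\in I.
\]
\end{lemma}
\begin{proof}
Let $r=8/\eps$. As $\rho\to\infty$, the ratio $p_1(\rho)/p_r(\rho)$ tends to $1/r$ if $\alpha<2$, and to $0$ if $\alpha=2$. So there is $A$ such that $p_1\le(\eps/4)p_r$ outside $B(0,A)$. Choose $h_0\in(0,1/2)$ such that $p_{1+2h}\ge(1-\eps/4)p_1$ on $B(0,A)$ for $0\le h\le2h_0$.

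By the definition of $S$, there is $\sigma\in(S/(1+h_0),S]$ with $U_\sigma\mu(z)>k$. We take $I=[(1+h_0)\sigma,(1+2h_0)\sigma]$. This interval lies in $(0,2S]$ and has length at least $h_0S/2$. By translating, rescaling and multiplying $\mu$ by a constant, we may assume that $z=0$ and $\sigma=k=1$. Then $U_s\mu(0)\le1$ for $s\ge1+h_0$. Let $f=R\mu(1,\cdot)$. By (\ref{eq2.3}),
\[
\int p_1f\,dm=U_1\mu(0)>1,\qquad\int p_rf\,dm\le U_{(1+r)/2}\mu(0)\le1.
\]
Consequently, there is a function $f_0$ with $0\le f_0\le f\fch_{B(0,A)}$ and $\int p_1f_0\,dm=1-\eps/4$.

Fix $h\in[h_0,2h_0]$ and put $Y=P_hf_0(X_{1+h})$. By (\ref{eq2.3}), $Y\le R\mu(Z^0_{1+h})$. Furthermore,
\[
Y\le M_0:=\frac{p_{h_0}(0)}{p_1(A)},\qquad\BE Y=\int p_{1+2h}f_0\,dm\ge1-\frac\eps2.
\]
It follows that $\BP(Y\ge1-\eps)\ge\eps/(2M_0)$. By Markov's inequality, $\BP(R\mu(Z^0_{1+h})>1/\eta)\le\eta$. The lemma therefore holds with $\eta=\min\{h_0/2,\eps/(6M_0)\}$.
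\end{proof}

\begin{proposition}
\label{prop4.3}
Let $K\subset\BR^{1+d}$ be compact, let $\lambda|_K\ll m$, and let $0<b<a$, $c\ge0$. If $g(aR\mu-R\lambda-c)$ is integrable on an open set $O\supset K$, then $W_b\mu<\infty$ $\mu$-a.e.\ on $K$.
\end{proposition}
\begin{proof}
Define
\[
f=\frac{g(aR\mu-R\lambda-c)}{R\mu}\quad\mbox{on }O\cap\{0<R\mu<\infty,\ R\lambda<\infty\},
\]
and $f=0$ elsewhere. By (\ref{eq2.4}), for $\mu$-a.e.\ $z$,
\begin{equation}
\label{eq4.3}
\BE\int_0^\infty f(Z^z_s)\,ds<\infty.
\end{equation}
Choose $\eps\in(0,1)$ with $(a-2\eps)(1-\eps)\ge b(1+\eps)$, and let $\eta$ be given by Lemma \ref{lem4.2}. Fix $z\in K$ at which (\ref{eq4.3}) holds and at which (\ref{eq4.1}) holds with $\eta/2$ in place of $\eta$. By Lemma \ref{lem4.1}, $\mu$-a.e.\ $z\in K$ has these properties. For $j\ge0$, put
\[
k_j=(1+\eps)^j,\qquad\sigma_j=S_{k_j}\mu(z),\qquad Q_j=\{(1-\eps)k_j\le R\mu\le k_j/\eta\}.
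\]

Recall that $\sigma_j\to0$. Let $j$ be large, assume that $\sigma_j>0$, and let $I_j$ be the interval from Lemma \ref{lem4.2} for $k=k_j$. Then $I_j\subset(0,s_0)$ and $\BP(Z^z_s\notin O)\le\eta/2$ for $s\in I_j$. So for a.e.\ $s\in I_j$, with probability at least $\eta$, the point $Z^z_s$ lies in
\[
Q_j\cap O\cap\{R\lambda\le\eps R\mu+M\}.
\]
For large $j$, on this set we have
\[
aR\mu-R\lambda-c\ge(a-\eps)R\mu-M-c\ge(a-2\eps)R\mu\ge bk_{j+1},
\]
and hence $f\ge\eta g(bk_{j+1})/k_j$. Therefore, for all large $j$,
\[
\BE\int_0^\infty(f\fch_{Q_j})(Z^z_s)\,ds\ge\eta^3\,\frac{g(bk_{j+1})\,\sigma_j}{k_j}
\ge\frac{\eta^3}\eps\int_{k_j}^{k_{j+1}}g(bk)\,S_k\mu(z)\,\frac{dk}{k^2}.
\]
This is also true if $\sigma_j=0$. The function $\sum_j\fch_{Q_j}$ is bounded, so summing over $j$ and using (\ref{eq4.3}) we conclude that $W_b\mu(z)<\infty$.
\end{proof}

\section{Structure of good and reduced measures}
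\label{sec5}

To apply the preceding results in the elliptic case, we lift $\mu\in\MM_b^+(D)$ to the space-time measure
\[
\bar\mu=\fch_{(0,3)}(t)\,dt\otimes\mu.
\]
For $1\le t\le3$ we have $R\bar\mu(t,y)=\int_0^tP_r\mu(y)\,dr$. Also, $\int_1^\infty p^D_r(x,y)\,dr\le p_1(0)\BE\zeta_x$ by the semigroup property. Together with (\ref{eq2.5}), this gives
\begin{equation}
\label{eq5.1}
G\mu(y)-C\|\mu\|\le R\bar\mu(t,y)\le G\mu(y)+C\dist(y,D^c)^{-d}\|\mu\|,\quad(t,y)\in[1,3]\times D.
\end{equation}
In the parabolic case no lifting is needed. For $\mu\in\MM_b^+(E)$, (\ref{eq2.5}) gives
\begin{equation}
\label{eq5.2}
G\mu(t,y)\le R\mu(t,y)\le G\mu(t,y)+C\dist(y,D^c)^{-d}\|\mu\|,\quad(t,y)\in E.
\end{equation}
In both cases it follows that $G\mu$ is bounded on sets at positive distance from the support of $\mu$.

\begin{lemma}
\label{lem5.1}
Let $\mu\in\MM^+_b(D)$ and $0<b<a$. There is a constant $C$ such that for all $x\in D$,
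\begin{align*}
W_b\bar\mu(\tau,x)&\le C\big(1+W_a\mu(x)\big),\quad\tau\in(0,3),\\
W_b\mu(x)&\le C\big(1+W_a\bar\mu(\tau,x)\big),\quad\tau\in[1,2].
\end{align*}
\end{lemma}
\begin{proof}
Let $N_s=\int_s^1P_r\mu(x)\,dr$ for $s<1$, and $N_s=0$ for $s\ge1$. By (\ref{eq2.6}), $U_s\bar\mu(\tau,x)$ is the integral of $r\mapsto P_r\mu(x)$ over a subinterval of $(s,\infty)$ of length at most $3$. If $\tau\in[1,2]$ and $s<1$, this interval contains $(s,1)$. Thus
\begin{equation}
\label{eq5.3}
U_s\bar\mu(\tau,x)\le N_s+3p_1(0)\|\mu\|,\qquad\mbox{and}\qquad U_s\bar\mu(\tau,x)\ge N_s\quad\mbox{if }\tau\in[1,2].
\end{equation}

We next compare $N_s$ with (\ref{eq2.7}). Let $\tilde p_r$ be the analogue of $p_r$ in dimension $d+2$. Then $-\partial_\rho p_r(\rho)=2\pi\rho\,\tilde p_r(\rho)$. This is immediate for $\alpha=2$ and follows by subordination for $\alpha<2$. Put $\psi(r)=2\pi\tilde p_r(1)$. We have $\psi(r)\le Cr^{-(d+2)/\alpha}$, and the formula for the Riesz kernel in $\BR^{d+2}$ shows that $\int_0^\infty\psi(r)\,dr=\kappa$. By scaling, $-\partial_\rho p_r(\rho)=\rho^{-d-1}\psi(r\rho^{-\alpha})$. Hence, for $s<1$,
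\[
N_s=\int_0^\infty\frac{\mu(B(x,\rho))}{\rho^{d-\alpha}}\Big(\int_{s\rho^{-\alpha}}^{\rho^{-\alpha}}\psi(r)\,dr\Big)\frac{d\rho}\rho.
\]

Let $\eps>0$, and let $A\ge4$ be large. If $As\le\rho^\alpha\le1/A$, the inner integral is at least $\int_{1/A}^A\psi\ge(1-\eps)\kappa$. For an upper bound, put $\rho_0=(s/A)^{1/\alpha}\le1/2$. The range $\rho_0\le\rho\le1$ contributes at most $U_{s/A}\mu(x)$ to $N_s$. The range $\rho>1$ contributes at most $\|\mu\|\int_0^1p_r(1)\,dr$. For $\rho<\rho_0$ the inner integral is at most $C(\rho^\alpha/s)^{\beta}$, where $\beta=(d+2-\alpha)/\alpha>0$. So this range contributes at most
\[
CA^{-\beta}\mu(B(x,\rho_0))\rho_0^{\alpha-d}\le C'A^{-\beta}U_{s/A}\mu(x)\le\eps U_{s/A}\mu(x).
\]
We conclude that there are $A$ and $c$, independent of $x$ and $s$, such that
\[
(1-\eps)U_{As}\mu(x)-c\le N_s\le(1+\eps)U_{s/A}\mu(x)+c,\quad s>0.
\]

Take $\eps$ with $b/a<1-\eps$. By (\ref{eq5.3}) and the last display, there is $k_0$ such that for $k\ge k_0$,
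\[
S_k\bar\mu(\tau,x)\le AS_{bk/a}\mu(x),\qquad\mbox{and}\qquad S_k\mu(x)\le AS_{bk/a}\bar\mu(\tau,x)\quad\mbox{if }\tau\in[1,2].
\]
For $1\le k\le k_0$ the left-hand sides are uniformly bounded. The lemma now follows by a change of variable in (\ref{eq2.8}).
\end{proof}

The remaining statements of this section hold in the elliptic and in the parabolic case.

\begin{lemma}
\label{lem5.2}
Let $\mu,\lambda\in\MM_b^+(E)$, let $K\subset E$ be compact, and let $0<b<a$.
\begin{enumerate}[\rm(i)]
\item If $W_a\mu$ is bounded on $K$, then $g(bG(\mu|_K)+c)\in L^1(E)$ for every $c\ge0$.
\item If $\lambda|_K\ll m$ and $g(aG\mu-G\lambda)\in L^1(E)$, then $W_b\mu<\infty$ $\mu$-a.e.\ on $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $a'\in(b,a)$.

(i) Let $\nu=\mu|_K$. Then $W_a\nu\le W_a\mu$ is bounded on $K$. In the parabolic case, the assertion follows from Corollary \ref{cor3.3} and (\ref{eq5.2}). In the elliptic case, $\int W_{a'}\bar\nu\,d\bar\nu<\infty$ by Lemma \ref{lem5.1}, and we use Corollary \ref{cor3.3} and (\ref{eq5.1}).

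(ii) Let $D'$ be an open set with closure in $D$ which contains $K$ (in the parabolic case, the spatial projection of $K$). In the parabolic case, $R\mu=R\lambda=0$ for $t\le0$. So by (\ref{eq5.2}), $g(aR\mu-R\lambda-c)$ is integrable on $(-\infty,T)\times D'$ for large $c$, and Proposition \ref{prop4.3} applies. In the elliptic case, by (\ref{eq5.1}), $g(aR\bar\mu-R\bar\lambda-c)$ is integrable on $(1,3)\times D'$ for large $c$. By Proposition \ref{prop4.3}, $W_{a'}\bar\mu<\infty$ $\bar\mu$-a.e.\ on $[3/2,2]\times K$. Lemma \ref{lem5.1} and Fubini's theorem complete the proof.
\end{proof}

We can now prove the main theorem.

\begin{theorem}
\label{th5.3}
Let $g$ be a continuous nondecreasing function vanishing on $(-\infty,0]$. Let $\mu\in\MM_b(E)$, and let $\theta=\theta_{\mu^+}$ be defined by {\rm(\ref{eq2.9})}. Then
\[
\mu^*=\theta\cdot\mu^+-\mu^-
\]
is the largest good measure not exceeding $\mu$. Moreover, the following are equivalent.
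\begin{enumerate}[\rm(a)]
\item $\mu$ is good.
\item $W_a\mu^+<\infty$ $\mu^+$-a.e.\ for every $a\in(0,1)$.
\item There is an increasing sequence of compact sets $K_n\subset E$ such that $\mu^+(E\setminus K_n)\to0$ and $g(aG(\mu^+|_{K_n}))\in L^1(E)$ for all $n$ and all $a\in(0,1)$.
\end{enumerate}
\end{theorem}
\begin{proof}
{\em Step 1.} We show that $\mu^*$ is good. Fix $n\ge3$. For $i=2,\dots,n-1$, let $A_i=\{i/n<\theta\le(i+1)/n\}\cap E$. The function $W_{i/n}\mu^+$ is finite on $A_i$. Hence it is bounded on some compact set $F_i\subset A_i$ with $\mu^+(A_i\setminus F_i)\le n^{-2}$. Put
\[
\nu_{n,i}=\frac{i-1}n\,\mu^+|_{F_i},\qquad\nu_n=\sum_{i=2}^{n-1}\nu_{n,i}.
\]
The sets $F_i$ have disjoint neighbourhoods, and $G\nu_{n,i}$ is bounded outside the $i$-th of them. So $G\nu_n\le\max_iG\nu_{n,i}+c$ for some constant $c$. By Lemma \ref{lem5.2}(i),
\[
g(G\nu_n)\le\sum_ig(G\nu_{n,i}+c)\in L^1(E).
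\]
By Lemma \ref{lem2.1}(iii), $\nu_n-\mu^-$ is good. Since $\|\theta\cdot\mu^+-\nu_n\|\le(2\|\mu\|+1)/n$, Lemma \ref{lem2.1}(ii) shows that $\mu^*$ is good. Clearly $\mu^*\le\mu$.

{\em Step 2.} Let $\nu\le\mu$ be good, and let $u$ be the solution with datum $\nu$. We show that $\nu\le\mu^*$. We have $\nu^-\ge\mu^-$ and $\nu^+=\phi\cdot\mu^+$ with a Borel function $0\le\phi\le1$. It suffices to prove that $\phi\le\theta$ $\mu^+$-a.e.

Let $B$ be a Borel set which carries $\nu^+$ and is $\nu^-$-null. Fix $a\in(0,1)$ and a compact set $K\subset B\cap\{\phi>a\}$, and put
\[
\lambda=\mu^+|_{E\setminus K}+\nu^-+g(u)\cdot m.
\]
Then $\lambda|_K\ll m$ and $\nu-g(u)\cdot m\ge a\mu^+-\lambda$. Hence $u\ge aG\mu^+-G\lambda$, and so $g(aG\mu^+-G\lambda)\in L^1(E)$. By Lemma \ref{lem5.2}(ii), $\theta\ge a$ $\mu^+$-a.e.\ on $K$. The set $\{\phi>a\}\setminus B$ is $\mu^+$-null, so by inner regularity $\theta\ge a$ $\mu^+$-a.e.\ on $\{\phi>a\}$. Letting $a$ run over the rationals we get $\phi\le\theta$ $\mu^+$-a.e.

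{\em Step 3.} By Steps 1 and 2, $\mu$ is good if and only if $\theta=1$ $\mu^+$-a.e., which is (b). Assume (b). For every $\delta>0$ there is a compact set $K\subset E$ with $\mu^+(E\setminus K)<\delta$ on which each of the countably many functions $W_{1-1/j}\mu^+$ is bounded. Taking finite unions of such sets and using Lemma \ref{lem5.2}(i) we obtain (c). Finally, assume (c). By Lemma \ref{lem2.1}(iii), the measures $(1-1/n)\mu^+|_{K_n}-\mu^-$ are good. They converge to $\mu$, so (a) follows from Lemma \ref{lem2.1}(ii).
\end{proof}

By Remark \ref{rem2.2}, the theorem contains formula (\ref{eq1.3}).

\begin{remark}
Let $g(u)=u^q$, $q>1$. Then the convergence of $W_a\mu$ does not depend on $a>0$, so $\theta$ takes only the values $0$ and $1$. In the elliptic case the test reads $\int_0^1(U_s\mu^+(x))^{q-1}\,ds<\infty$. By the discrete Hardy inequality on dyadic radii, this is equivalent to
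\[
\int_0^1\Big(\frac{\mu^+(B(x,r))}{r^{d-\alpha}}\Big)^{q-1}r^{\alpha-1}\,dr<\infty.
\]
This integral is the Wolff potential associated with the Bessel capacity of order $\alpha$ and exponent $q/(q-1)$ (see \cite{HW}). Thus for powers our condition agrees with that of \cite{BP1}.
\end{remark}

\section{Exponential nonlinearities}
\label{sec6}

For exponential $g$, the test depends only on the rate of growth of $U_s\mu$ as $s\downarrow0$. We use the conventions $1/0=\infty$ and $1/\infty=0$.

\begin{theorem}
\label{th6.1}
Let $g(u)=e^{u^q}-1$ with $q>0$, and let $\mu\in\MM_b(E)$. Put
\[
\Lambda(z)=\limsup_{s\downarrow0}\frac{U_s\mu^+(z)}{(\log(1/s))^{1/q}}.
\]
Then, in the elliptic and in the parabolic case,
\[
\mu^*=\min\{1,1/\Lambda\}\cdot\mu^+-\mu^-.
\]
In particular, $\mu$ is good if and only if $\Lambda\le1$ $\mu^+$-a.e.
\end{theorem}
\begin{proof}
By Theorem \ref{th5.3}, it suffices to show that $\theta_{\mu^+}=\min\{1,1/\Lambda\}$. We fix $z$ and omit $\mu^+$ and $z$ from the notation.

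Let $0<a<b<1/\Lambda$. Then $U_s\le b^{-1}(\log(1/s))^{1/q}$ for small $s$. Since $S_k\to0$, it follows that $S_k\le e^{-(bk)^q}$ for large $k$. Hence $W_a<\infty$.

Conversely, let $W_a<\infty$ and $0<b<a$. By monotonicity, $k^{-2}g(a(k-1))S_k\le W_a$ for $k\ge2$. So $S_k<e^{-(bk)^q}$ for large $k$. For small $s$, take $k=b^{-1}(\log(1/s))^{1/q}$. Then $S_k<s$, and therefore $U_s\le k$. Thus $\Lambda\le1/b$, and letting $b\uparrow a$ we get $a\le1/\Lambda$.
\end{proof}

\begin{corollary}
\label{cor6.2}
Consider problem {\rm(\ref{eq1.1})} with $\mu\in\MM_b(D)$.
\begin{enumerate}[\rm(i)]
\item If $d\ge2$ and $g(u)=e^u-1$, then $\mu^*=\min\{1,4\pi/\Theta\}\cdot\mu^+-\mu^-$, where $\Theta$ is given by {\rm(\ref{eq1.4})}.
\item If $d=2$ and $g(u)=e^{u^2}-1$, then $\mu^*=\min\{1,2\sqrt2\,\pi/\Theta'\}\cdot\mu^+-\mu^-$, where $\Theta'$ is given by {\rm(\ref{eq1.5})}.
\end{enumerate}
\end{corollary}
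\begin{proof}
Take $\alpha=2$ and $s=r^2$ in (\ref{eq2.7}). Since $1/\kappa=|S^{d-1}|=2\pi\omega_{d-2}$, we have $\Lambda=\Theta/(4\pi)$ in case (i) and $\Lambda=\Theta'/(2\sqrt2\,\pi)$ in case (ii).
\end{proof}

\begin{remark}
Corollary \ref{cor6.2}(i) contains the results of \cite{Va} and \cite{BLOP}. If $d=2$, then $\Theta(x)=\mu^+(\{x\})$, which gives V\'azquez's theorem. Let $d\ge3$ and $0\le\mu\le4\pi\HH^{d-2}$. For $c>4\pi$, let $A$ be the set where the ordinary upper $(d-2)$-density of $\mu$ exceeds $c$. By \cite[Theorem 2.56]{AFP}, $\mu(A)\ge c\HH^{d-2}(A)\ge c\mu(A)/(4\pi)$, so $\mu(A)=0$. Since $\Theta$ is at most the upper density, $\mu$ is good.
\end{remark}

\begin{example}
Let $d\ge3$, $g(u)=e^u-1$ and $\mu=h\cdot\HH^{d-2}|_M$, where $M\subset D$ is countably $(d-2)$-rectifiable and $h\ge0$ is integrable on $M$. The $(d-2)$-density of $\mu$ exists and equals $h$ at $\mu$-a.e.\ point, so $\Theta=h$ $\mu$-a.e. The reduced measure for (\ref{eq1.1}) is therefore
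\[
\mu^*=\min\{h,4\pi\}\cdot\HH^{d-2}|_M.
\]
\end{example}

\begin{example}
Consider the initial value problem
\[
\partial_tu+(-\Delta)^{\alpha/2}u+g(u)=0\quad\mbox{in }(0,T)\times D,\qquad u(0)=\mu_0\in\MM_b^+(D).
\]
This is (\ref{eq1.7}) with $\mu=\delta_0\otimes\mu_0$, and (\ref{eq2.6}) gives $U_s\mu(0,x)=P_{2s}\mu_0(x)$. If $\mu_0=\delta_x$, then $S_k\mu(0,x)=ck^{-\alpha/d}$. For $g(u)=u^q$ a solution thus exists exactly when $q<1+\alpha/d$, which for $\alpha=2$ is the result of Brezis and Friedman \cite{BrF}. For $g(u)=e^u-1$ and arbitrary $\mu_0$, Theorem \ref{th6.1} shows that a solution exists if and only if
\[
\limsup_{s\downarrow0}\frac{P_s\mu_0(x)}{\log(1/s)}\le1\quad\mbox{for $\mu_0$-a.e. }x.
\]
\end{example}

\end{document}
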